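# An optimal stress criterion and finite-time blow-up for the planar Oldroyd-B system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lei, Masmoudi and Zhou proved that a solution of the planar Oldroyd-B system keeps its Hölder regularity if the stress lies in $L^1_T\mathrm{BMO}\cap L^\infty_TL^1$. We show that the second condition can be dropped. Under any of the usual energy hypotheses, we replace the first by a weaker one: the Cesàro means of the time-integrated dyadic blocks of the trace-free stress have lower limit below $c_0\alpha$, where $\alpha$ is the Hölder exponent. This threshold is optimal up to an absolute constant. For every small $\alpha$ we construct a finite-energy, unforced solution that starts from rest, has nonnegative conformation tensor, and blows up in finite time, with these means at most $C\alpha$.

## 1. Introduction

We study the system of [10] on $\mathbb R^2$:
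$$\partial_tv+v\cdot\nabla v+\nabla p=\Delta v+\operatorname{div}\tau,\qquad \operatorname{div}v=0,\tag{1}$$
$$\partial_t\tau+v\cdot\nabla\tau=\nabla v\,\tau+\tau\,\nabla v^{T}+D(v).\tag{2}$$
Here $\tau$ is symmetric, $(\nabla v)_{ik}=\partial_kv_i$ and $2D(v)=\nabla v+\nabla v^T$. In terms of the conformation tensor $A=I+2\tau$, equation (2) reads
$$\partial_tA+v\cdot\nabla A=\nabla v\,A+A\,\nabla v^T.\tag{3}$$
Thus $\det A$ is constant along trajectories, and $A\ge0$ is preserved.

We write $\tau^\circ=\tau-\frac12(\operatorname{tr}\tau)I$, $\|\cdot\|_p$ for the $L^p$ norm, $L^r_TX=L^r(0,T;X)$, and $\mathbb P$ for the Leray projector. The inhomogeneous Littlewood–Paley blocks are $\Delta_q$, $q\ge-1$, and $S_q=\sum_{k<q}\Delta_k$, as in [1].

Let $0<\alpha<1$ and $T<\infty$. A *$C^\alpha$ solution* on $[0,T)$ is a solution such that, for all $T'<T$,
$$v,\tau\in C([0,T'];L^2),\qquad v\in L^2_{T'}H^1\cap L^\infty_{T'}C^{1+\alpha},\qquad \tau\in L^\infty_{T'}C^\alpha .$$
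It *blows up at $T$* if $\|v(t)\|_{C^{1+\alpha}}+\|\tau(t)\|_{C^\alpha}$ is unbounded on $[0,T)$.

### Previous results

Chemin and Masmoudi [2] excluded blow-up when $\tau\in L^1_TL^\infty\cap L^2_TL^2$. Lei, Masmoudi and Zhou [10] excluded it when $\tau\in L^1_T\mathrm{BMO}$ and $\tau\in L^\infty_TL^1$. They noted that the first condition can be weakened to $\tau\in L^1_TB^0_{\infty,\infty}$, or to smallness of Planchon's quantity [12]
$$\mathcal P=\lim_{\delta\to0}\ \sup_q\int_{T-\delta}^T\|\Delta_q\tau\|_\infty\,dt .$$
They also noted that the second condition can be replaced by $\tau\in L^2_TL^2$, or by $A(0)>0$ and $\det A(0)>1$.

To my knowledge these remain the best stress criteria for (1)–(2). Related results are the $L^1_TL^\infty$ criterion for creeping flow [9], mild ill-posedness in $L^\infty$ [5], and the recent velocity criterion $\nabla v\in L^1_TB^0_{\infty,1}$ [11]. The sharpness examples in [11] are static, not solutions. I know of no earlier finite-energy singular solution of (1)–(2); see [15] for a recent account of the large-data problem.

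### New results

Define
$$\Theta=\liminf_{N\to\infty}\frac1N\sum_{q=0}^N\int_0^T\|\Delta_q\tau^\circ\|_\infty\,dt,\qquad 
\mu(t)=\sup_{N\ge2}\frac1{N\log N}\sum_{q=0}^N\|\Delta_q\tau^\circ(t)\|_\infty .$$

**Theorem 1.** *There is an absolute constant $c_0>0$ with the following property. Let $(v,\tau)$ be a $C^\alpha$ solution on $[0,T)$ satisfying at least one of:*

- *(a) $\tau(0)\in L^1$ and $I+2\tau(0)\ge0$;*
- *(b) $\tau\in L^\infty_TL^1$;*
- *(c) $\tau\in L^2_TL^2$;*
- *(d) $\tau\in L^1_T\mathrm{BMO}$.*

*If $\Theta<c_0\alpha$, or if $\mu\in L^1(0,T)$, the solution does not blow up at $T$.*

For each $\delta>0$ we have $\int_0^{T-\delta}\|\Delta_q\tau\|_\infty dt\to0$ as $q\to\infty$. Hence $\Theta\le\mathcal P$. Also $\mathcal P=0$ when $\tau\in L^1_T\mathrm{BMO}$. So Theorem 1 contains the criteria of [2, 10] listed above, and **$\tau\in L^1_T\mathrm{BMO}$ alone prevents blow-up**, with no sign condition.

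Unlike smallness of $\mathcal P$, the condition on $\Theta$ ignores the trace, concerns only a subsequence of $N$, and allows $\int_0^T\|\Delta_q\tau^\circ\|_\infty dt$ to be unbounded in $q$.

**Theorem 2.** *There are absolute constants $\alpha_0,C>0$ such that for every $\alpha\in(0,\alpha_0]$ there is a $C^\alpha$ solution on a finite interval $[0,T)$ with the following properties.*

1. *$v(0)=0$, and $\tau(0)\in W^{1,2/(1-\alpha)}\subset C^\alpha$ has compact support. Away from the origin, $I+2\tau(0)$ is smooth and positive definite. No other $C^\alpha$ solution has these data.*
2. *The solution blows up at $T$:*
$$\frac{\alpha}{C(T-t)}\le\|\tau(t)\|_\infty\le\frac{C\alpha}{T-t}\qquad(0\le t<T).$$
3. *$\sup_q\int_0^T\|\Delta_q\tau\|_\infty\,dt\le C\alpha$. In particular $\Theta\le\mathcal P\le C\alpha$.*
4. *$\tau\in L^\infty_T(L^2\cap L^{1/\alpha})$ and $v\in L^\infty_T(L^2\cap W^{1,4})$.*

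Thus, for $C^\alpha$ solutions with $\alpha\le\alpha_0$, the threshold $c_0\alpha$ is optimal up to an absolute factor. Moreover, in a criterion valid for all $C^\alpha$ solutions and all $\alpha$, the space $L^1_T\mathrm{BMO}$ cannot be replaced by $L^{1,\infty}_TL^\infty$, nor by $L^\infty_TL^p$ with $2\le p<\infty$.

**Corollary 3.** *Fix $\alpha\le\alpha_0$ and let $T$ be as in Theorem 2. There is a bounded subset of $C^\alpha\cap L^1$ which, for every $M$, contains some $\tau_0\in C_c^\infty$ with $I+2\tau_0>0$ everywhere such that no $C^\alpha$ solution on $[0,T)$ with data $(0,\tau_0)$ satisfies $|\tau|\le M$.*

I do not prove blow-up from smooth data, from data with $A(0)$ uniformly positive, or in the presence of a relaxation term. In Theorem 2, $A(0)$ vanishes at the origin.

### Sources of ideas

The proof of Theorem 1 refines the Hölder estimates of [10]. Partial sums of dyadic blocks were used by Vishik [14], and logarithmic refinements of such criteria appear in [7].

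The construction uses the hyperbolic symmetry of Kiselev and Šverák [6], and Elgindi's idea [4] that for small $\alpha$ the strain from many scales dominates local effects. From Córdoba, Martínez-Zoroa and Zheng [3] I take the use of separated layers governed by a triangular ODE system normalized at the blow-up time. The new ingredients are the placement of the layers (Lemma 4), an estimate uniform in their aspect ratio (Lemma 6), and a fixed-point scheme in which every PDE is solved forward in time, as viscosity requires.

## 2. Proof of Theorem 1

In this section $C,c$ are absolute constants, independent of $\alpha$. Constants $K$ may depend on $\alpha$, $T$ and the solution, but not on $t,q,N$. Write $v_q=\Delta_qv$, $\tau_q=\Delta_q\tau$ and $D_t=\partial_t+v\cdot\nabla$.

**Step 1: energy.** We claim that each of (a)–(d) implies
$$v\in L^\infty_TL^2,\qquad\nabla v\in L^2_TL^2,\qquad\tau_{-1}\in L^1_TL^\infty.\tag{4}$$
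We have
$$\tfrac d{dt}\|v\|_2^2+2\|\nabla v\|_2^2=-2\int\tau:\nabla v,\qquad D_t\operatorname{tr}\tau=2\,\tau:\nabla v.$$
The first identity settles (c). In cases (a) and (b), the quantity $\|v\|_2^2+\int\operatorname{tr}\tau+2\int_0^t\|\nabla v\|_2^2$ is finite and constant. This settles (b).

In case (a), $\operatorname{tr}\tau\ge\sqrt{\det A}-1$, and the right side has finite, constant $L^1$ norm. Hence the first two bounds in (4) hold, and $\|\operatorname{tr}\tau\|_1$ is bounded. The third follows from $|A|\le2+2\operatorname{tr}\tau$.

In case (d), let $\Psi=\sqrt{1+|\tau|^2}-1$. Then $|D_t\Psi|\le C|\tau||\nabla v|$, $|\tau|^2=\Psi^2+2\Psi$ and $\|\Psi\|_{\rm BMO}\le C\|\tau\|_{\rm BMO}$. The inequality $\|f\|_2^2\le C\|f\|_1\|f\|_{\rm BMO}$ (see [8]) gives
$$\tfrac d{dt}\big(\|v\|_2^2+\|\Psi\|_1\big)+\|\nabla v\|_2^2\le C\|\tau\|_2^2\le C(1+\|\tau\|_{\rm BMO})\|\Psi\|_1 .$$
Gronwall's lemma and $|\tau|\le1+\Psi$ give (4).

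From now on only (4) is used. It implies $v\in L^4_TL^4$. Moving the initial time towards $T$, we may assume that $\|v\|_{L^4_TL^4}$ is smaller than any prescribed absolute constant. Set
$$H(t)=\sum_{q\ge0}\int_0^t\|\tau_q^\circ\|_\infty,\qquad V(t)=\sum_{q}2^q\|v_q(t)\|_\infty,$$
$$Y(t)=\sup_{t'\le t,\ q}2^{q\alpha}\|\tau_q(t')\|_\infty,\qquad Z(t)=\sup_{t'\le t,\ q}2^{q(1+\alpha)}\|v_q(t')\|_\infty .$$
These are finite for $t<T$, and blow-up means that $Y+Z$ is unbounded.

**Step 2.** We prove
$$\int_0^t\big(V+\|\tau\|_\infty\big)\le K+CH(t).\tag{5}$$
The function $\det A=(1+\operatorname{tr}\tau)^2-2|\tau^\circ|^2$ is bounded, so $\|\tau\|_\infty\le K+C\|\tau^\circ\|_\infty$. With (4), this handles $\|\tau\|_\infty$.

Since $\mathbb P\operatorname{div}\tau=\mathbb P\operatorname{div}\tau^\circ$, Duhamel's formula gives, for $q\ge0$,
$$\|v_q(t)\|_\infty\le Ce^{-c4^qt}\|v_q(0)\|_\infty+C2^q\!\int_0^t\! e^{-c4^q(t-t')}\big(\|\tau_q^\circ\|_\infty+\|\Delta_q(v\otimes v)\|_\infty\big)dt'.\tag{6}$$
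Also $\|v_{-1}\|_\infty\le K$. Therefore
$$\int_0^tV\le K+CH(t)+C\int_0^t\sum_q\|\Delta_q(v\otimes v)\|_\infty.$$

For $i\le k$, Bernstein's inequality bounds $\sum_q\|\Delta_q(v_i\otimes v_k)\|_\infty$ by $C4^k\|v_i\|_2\|v_k\|_2$. If $i\le k-3$, only boundedly many $q$ contribute, so the sum is also at most $C2^i\|v\|_2\|v_k\|_\infty$. Fix $L\ge3$. Using the second bound for $i\le k-L$ and the first otherwise,
$$\sum_q\|\Delta_q(v\otimes v)\|_\infty\le C_L\|v\|_{H^1}^2+C2^{-L}\|v\|_2V .$$
By (4), the first term is integrable on $(0,T)$, and the second is absorbed if $L$ is large. This proves (5).

**Step 3.** We prove
$$Y(t)+Z(t)\le Ke^{C_0H(t)},\qquad C_0\text{ absolute}.\tag{7}$$
Write $v\otimes v=\sum_k(S_kv\otimes v_k+v_k\otimes S_{k+1}v)$ and use $\|S_kv\|_\infty\le C2^{k/2}\|v\|_4$. This gives
$$\|\Delta_q(v\otimes v)\|_\infty\le C2^{-q(\alpha+1/2)}\|v\|_4Z.$$
By (6) and Hölder's inequality in time, $Z\le K+CY+C\|v\|_{L^4_TL^4}Z$. Hence $Z\le K+CY$.

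Next,
$$D_t\tau_q=[v\cdot\nabla,\Delta_q]\tau+\Delta_q\big(\nabla v\,\tau+\tau\nabla v^T+D(v)\big).$$
The commutator $[S_{q-3}v\cdot\nabla,\Delta_q]\tau$ involves only the $\tau_k$ with $|k-q|\le2$. By the mean value theorem it is bounded by $C2^{-q\alpha}VY$. For $k\ge q-3$,
$$[v_k\cdot\nabla,\Delta_q]\tau=v_k\cdot\nabla\tau_q-\Delta_q\operatorname{div}(v_k\otimes\tau)$$
is bounded by $C2^q\|v_k\|_\infty\|\tau\|_\infty$. These bounds sum to $C2^{-q\alpha}\|\tau\|_\infty Z$.

For the product, use Bony's decomposition
$$\nabla v\,\tau=\sum_k\nabla S_{k-2}v\,\tau_k+\sum_{|i-k|\le2}\nabla v_i\,\tau_k+\sum_k\nabla v_k\,S_{k-2}\tau .$$
After applying $\Delta_q$, the first and third sums involve only $|k-q|\le C$, and the second only $k\ge q-C$. The first two therefore contribute at most $C2^{-q\alpha}VY$, and the third at most $C2^{-q\alpha}\|\tau\|_\infty Z$. Integrating along trajectories,
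$$Y(t)\le K+C\int_0^t\big(1+V+\|\tau\|_\infty\big)(K+Y).$$
Gronwall's lemma and (5) give (7).

**Step 4: conclusion.** Put $c_0=(\log2)/C_0$. By (7),
$$\sum_{q>N}\|\tau_q^\circ(t)\|_\infty\le Ke^{C_0(H(t)-c_0\alpha N)}.\tag{8}$$
Suppose the solution blows up. Then $H$ is continuous, nondecreasing and unbounded, so there is $t_N<T$ with $H(t_N)=c_0\alpha N$. Integrating (8) over $[0,t_N]$ gives
$$\sum_{q=0}^N\int_0^T\|\tau_q^\circ\|_\infty\,dt\ge c_0\alpha N-K\qquad\text{for every }N.$$
Hence $\Theta\ge c_0\alpha$.

Taking instead $N=2+\lceil H(t)/(c_0\alpha)\rceil$ in (8) gives
$$H'\le K(1+\mu)(3+H)\log(3+H).$$
Since $H$ is unbounded, $\mu\notin L^1(0,T)$. ∎

## 3. The layers

The singular stress will be a bounded background plus infinitely many separated layers accumulating at the origin. Each layer carries tension in the $x_1$ direction. It generates a strain that stretches all the inner layers in that direction, and so increases their tension.

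### 3.1 The Stokes operator

Let $J=\operatorname{diag}(1,-1)$. Call a vector field $u$, or a matrix field $\Xi$, *equivariant* if $u(Ox)=Ou(x)$, respectively $\Xi(Ox)=O\Xi(x)O$, for $O=\pm J$. If $u$ is equivariant, then $u_k=0$ on $\{x_k=0\}$. If it is also divergence free and $C^1$ near $0$, then $\nabla u(0)$ is a multiple of $J$.

For compactly supported symmetric $\Xi$, let $\mathcal U\Xi=(-\Delta)^{-1}\mathbb P\operatorname{div}\Xi$. Differentiating the Stokeslet $\frac1{4\pi}(-I\log|x|+x\otimes x/|x|^2)$ gives
$$\mathcal U\Xi(x)=-\frac1{2\pi}\int\frac{(x-z)\cdot\Xi^\circ(z)(x-z)}{|x-z|^4}\,(x-z)\,dz .$$
This operator preserves equivariance. By the Calderón–Zygmund and Hardy–Littlewood–Sobolev inequalities, and by inspection of the kernel,
$$\|\nabla\mathcal U\Xi\|_p\le C_p\|\Xi\|_p\quad(1<p<\infty),\qquad\|\mathcal U\Xi\|_4\le C\|\Xi\|_{4/3},\tag{9}$$
$$|\nabla^k\mathcal U\Xi(x)|\le C_k\|\Xi\|_1\operatorname{dist}(x,\operatorname{supp}\Xi)^{-1-k}.\tag{10}$$
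If $0\notin\operatorname{supp}\Xi$ and $\theta$ is the polar angle of $z$, differentiation gives
$$\partial_1(\mathcal U\Xi)_1(0)=\frac1{4\pi}\int\frac{(\Xi_{11}-\Xi_{22})\cos4\theta+2\Xi_{12}\sin4\theta}{|z|^2}\,dz.\tag{11}$$

Let $Q=\{y:|y_1|<1,\ 1<|y_2|<2\}$, and let $n=(n^1,n^2)$ be a bounded vector field vanishing outside $Q$. For $g\ge0$ and $\ell>0$, put $P=\ell\operatorname{diag}(e^{-g},e^g)$. For $\Xi=e^{-2g}(n\otimes n)\circ P^{-1}$, the quantity (11) equals
$$\Phi(g,n):=\frac{e^{-4g}}{4\pi}\int_Q\frac{((n^1)^2-(n^2)^2)\cos4\theta+2n^1n^2\sin4\theta}{e^{-4g}y_1^2+y_2^2}\,dy,\tag{12}$$
where $\theta$ is the polar angle of $Py$. It does not depend on $\ell$.

### 3.2 The profile

**Lemma 4.** *There are $\chi\in C_c^\infty(Q)$, even in each variable, and constants $c>0$, $z_*\ge2$, such that:*

- *$\phi(g):=\Phi(g,\chi e_1)$ is Lipschitz on $[0,\infty)$ and $ce^{-4g}\le\phi(g)\le e^{-4g}$;*
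- *the solution of*
$$zG'(z)=\int_0^z\phi(G(z'))\,dz',\qquad G(0)=0,$$
*satisfies $0<G'\le1$, and $zG'(z)\ge3$ for $z\ge z_*-1$.*

*Proof.* Let $h(\xi)=(1-6\xi^2+\xi^4)/(1+\xi^2)^3$ and $\xi_*=\sqrt2-1$. Then $0<h\le1$ on $(-\xi_*,\xi_*)$ and $h(\xi_*)=0$. For small $\kappa>0$, take $\chi$ even in each variable, compactly supported in $Q\cap\{\xi_*-\kappa<|y_1/y_2|<\xi_*\}$, with $\int\chi^2y_2^{-2}dy=4\pi$. Then
$$\phi(g)=\frac{e^{-4g}}{4\pi}\int h(e^{-2g}y_1/y_2)\,\frac{\chi^2}{y_2^2}\,dy .$$
This gives the two-sided bound, with $c$ depending on $\chi$. With constants independent of $\kappa$, it also gives
$$|\phi'|\le L,\qquad \phi(0)\le C\kappa,\qquad \phi(g)\ge\tfrac12e^{-4g}\quad(g\ge1).$$

Picard iteration for $G(z)=\int_0^z\int_0^1\phi(G(\vartheta z'))\,d\vartheta\,dz'$ gives a unique global solution, with $0<G'\le1$. The function $\Pi=zG'$ is increasing, so $G\to\infty$.

Define $z_1$ by $G(z_1)=1$. Since $G'\le C\kappa+LG$, we have $z_1\to\infty$ as $\kappa\to0$. Finally $(\Pi^2)'=2z\phi(G)G'$, so
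$$\lim_{z\to\infty}\Pi(z)^2\ge2z_1\int_1^\infty\phi(g)\,dg>9$$
for small $\kappa$. ∎

Fix $\chi$ and $z_*$ once and for all. From now on $C,c$ are absolute constants, and $\alpha$ is sufficiently small. For $j\ge0$ set
$$\varepsilon=3\alpha,\qquad T=\varepsilon^9,\qquad s=T-t,\qquad \ell_j=T^{100}8^{-j},$$
$$\lambda_j=\frac{(1+\varepsilon)^j}T,\qquad m_j=\lambda_j-\lambda_0,\qquad M_j=\varepsilon\lambda_j=m_{j+1}-m_j,\qquad b_j(t)=\frac{M_j}{(1+m_js)^2}.$$
Direct integration, and the inequality $1+m_js\ge\lambda_js$ for $s\le T$, give
$$\int_0^Tb_j\,dt=\varepsilon,\qquad b_j\le\varepsilon\min\Big(\lambda_j,\ \frac1s,\ \frac1{\lambda_js^2}\Big).\tag{13}$$

### 3.3 The unknowns

Let $\mathcal K$ be the set of families $((n_j)_{j\ge0},w)$ of vector fields on $[0,T]\times\mathbb R^2$ with the following properties.

**(K1)** $n_j$ vanishes outside $Q$, $n_j(t,\pm Jy)=Jn_j(t,y)$, and
$$\|n_j-\chi e_1\|_{L^\infty_TW^{2,4}}\le\sqrt\varepsilon,\qquad\|\partial_tn_j\|_{L^{9/8}_TL^4}\le\lambda_j .$$

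**(K2)** $w$ is equivariant and divergence free, and
$$\|w\|_X:=\|w\|_{L^{9/8}_TW^{3,4}}+\|\partial_tw\|_{L^{9/8}_TW^{1,4}}+\|w\|_{L^\infty_TW^{1,4}}+\|\nabla w\|_{L^2_TL^2}\le1 .$$

Recall that $W^{2,4}\subset W^{1,\infty}$ is an algebra. Each $n_j$ is continuous, and its $W^{2,4}$ bound holds for every $t$. Also $\|w\|_{L^1_TW^{3,4}}\le T^{1/9}=\varepsilon$.

Given an element of $\mathcal K$, define recursively
$$g_0=0,\qquad a_j=M_j\Phi(g_j,n_j),\qquad g_{j+1}(t)=g_j(t)+\int_t^Ta_j,$$
and put $\gamma_j=-\dot g_j=\sum_{i<j}a_i$.

**Lemma 5.** *We have $0<a_j\le2M_je^{-4g_j}$ and $M_je^{-g_j}\le Cb_j$.*

*Proof.* By (12) and (K1), $|\Phi(g,n_j)-\phi(g)|\le C\sqrt\varepsilon\,e^{-4g}$ for $g\ge0$. Induction gives $g_j\ge0$ and the first claim.

Regard all functions as functions of $s$. Fix $j$, restrict to $m_js\le z_*$, and let $d(s)=\max_{i\le j}|g_i-G(m_is)|$. For $k\le j$,
$$\partial_s\big(g_k-G(m_ks)\big)=\sum_{i<k}\int_{m_i}^{m_{i+1}}\big[\Phi(g_i,n_i)-\phi(G(ms))\big]\,dm .$$
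In the $i$-th integral, $|ms-m_is|\le M_is\le\varepsilon(z_*+1)$. So the right side is bounded in absolute value by $Cm_j(d+\sqrt\varepsilon)$. Since $d(0)=0$, Gronwall's lemma gives $d\le C\sqrt\varepsilon$. Consequently
$$|s\gamma_j-m_js\,G'(m_js)|\le C\sqrt\varepsilon\qquad\text{whenever }m_js\le z_*.$$

If $m_js>z_*$, let $k<j$ be the largest index with $m_ks\le z_*$. Then $m_ks\ge z_*-\varepsilon(z_*+1)\ge z_*-1$. Lemma 4 yields
$$s\gamma_j\ge s\gamma_k\ge3-C\sqrt\varepsilon\ge2.$$
Integrating in $s$ gives $g_j\ge2\log(m_js/z_*)$. Together with $g_j\ge0$, this proves the second claim. ∎

Define
$$P_j=\ell_j\operatorname{diag}(e^{-g_j},e^{g_j}),\qquad r_j=\ell_je^{g_j},\qquad\Sigma_j=M_je^{-2g_j}(n_j\otimes n_j)\circ P_j^{-1},$$
$$U_j=\mathcal U\Sigma_j,\qquad\Sigma=\sum_j\Sigma_j,\qquad U=\sum_jU_j,\qquad v=U+w .$$
These fields are equivariant. By (11) and (12), $U_j(t,0)=0$ and $\nabla U_j(t,0)=a_jJ$.

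Lemma 5 and (13) give $0\le g_{j+1}-g_j\le C\varepsilon$. Hence, for small $\varepsilon$,
$$r_{j+1}\le r_j/6,\qquad \max(\lambda_j,e^{g_j})\le\ell_j^{-1/100},\qquad0\le\gamma_j\le2m_j.\tag{14}$$
The layer $\Sigma_j$ is supported in $P_j\overline Q\subset\{r_j\le|x|\le3r_j\}$, and these annuli are disjoint. The operator norms of $P_j$ and $P_j^{-1}$ are $r_j$ and $e^{g_j}/\ell_j$, and $\det P_j=\ell_j^2$. Therefore
$$\|\Sigma_j\|_p+\ell_j\|\nabla\Sigma_j\|_p\le Cb_j\ell_j^{2/p}\qquad(1\le p\le\infty).\tag{15}$$

The operator $f\mapsto\big(\nabla\mathcal U(f\circ P_j^{-1})\big)\circ P_j$ commutes with derivatives and has the same $L^4$ operator norm as $\nabla\mathcal U$. Thus, *whatever the aspect ratio of $P_j$*,
$$\|(\nabla U_j)\circ P_j\|_{W^{2,4}(\mathbb R^2)}\le Cb_j,\qquad\text{and so}\qquad\|\nabla U_j\|_\infty\le Cb_j.\tag{16}$$

## 4. Estimates on $\mathcal K$

The first lemma shows that, in the coordinates of layer $j$, the velocity is close to $\gamma_jJx$.

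**Lemma 6.** *Let $E_j=(\nabla v)\circ P_j-\gamma_jJ$ and $R_j(y)=P_j^{-1}v(P_jy)-\gamma_jJy$. Then*
$$\|E_j\|_{W^{2,4}(Q)}+\|R_j\|_{W^{2,4}(Q)}\le C\beta_j,\qquad\beta_j:=\sum_i6^{-|i-j|}b_i+\|w\|_{W^{3,4}} .$$
*Moreover $\int_0^T\beta_j\le C\varepsilon$ and $\|\beta_j\|_{L^{9/8}(0,T)}\le1+C\varepsilon\lambda_j$.*

*Proof.* The bounds on $\beta_j$ follow from (13) and (K2). Decompose
$$v-\gamma_jJx=U_j+w+\sum_{i<j}(U_i-a_iJx)+\sum_{i>j}U_i .$$
For each summand $u$, put $E=(\nabla u)\circ P_j$ and $R=(R^1,R^2)=P_j^{-1}u\circ P_j$. Since $P_j$ is diagonal and $u$ is equivariant,
$$R^1(y)=\int_0^{y_1}E_{11}(y_1',y_2)\,dy_1',\qquad R^2(y)=\int_0^{y_2}E_{22}(y_1,y_2')\,dy_2'.\tag{17}$$
Both integration operators are bounded on $W^{2,4}((-2,2)^2)$. The first is also bounded on $W^{2,4}(Q)$.

For $u=U_j$, use (16) and (17).

For $u=w$, use (17) and
$$\|E\|_{W^{2,4}((-2,2)^2)}\le C\big(\|\nabla w\|_\infty+r_j\|\nabla^2w\|_\infty+r_j^2\ell_j^{-1/2}\|\nabla^3w\|_4\big)\le C\|w\|_{W^{3,4}},$$
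where the last step follows from $r_j\le\ell_j^{99/100}$.

For the summand with index $i\ne j$ we claim
$$|\nabla^ku|\le C6^{-|i-j|}b_i\,r_j^{1-k}\qquad\text{on }P_jQ,\quad0\le k\le3.\tag{18}$$
If $i>j$, this follows from (10) and $\|\Sigma_i\|_1\le Cb_ir_i^2$, since $\Sigma_i$ is supported in $\{|x|\le r_j/2\}$. If $i<j$, then (10) gives $|\nabla^kU_i|\le Cb_ir_i^{1-k}$ on the disc $|x|\le3r_j\le r_i/2$. As $u$ and $\nabla u$ vanish at $0$, Taylor's formula gives (18).

By the chain rule, (18) bounds $E$ and $R^2=r_j^{-1}u_2\circ P_j$ in $W^{2,\infty}(Q)$ by $C6^{-|i-j|}b_i$. The first formula in (17) then bounds $R^1$. Summing over $i$ proves the lemma. ∎

The next lemma controls the inertial terms.

**Lemma 7.** *We have*
$$\|\Sigma\|_{L^\infty_TL^2}+\|\nabla U\|_{L^\infty_T(L^2\cap L^8)}+\|U\|_{L^\infty_TW^{1,4}}+\|\partial_tU\|_{L^{9/8}_TW^{1,4}}\le CT,\tag{19}$$
$$\|e^{t\Delta}U(0,\cdot)\|_{L^{9/8}_TW^{3,4}}\le CT,\qquad\|v\cdot\nabla v\|_{L^{9/8}_TW^{1,4}}\le CT^{4/9}.\tag{20}$$

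*Proof.* By (13) and (14), every series in $j$ below is dominated by $C\sum_j\ell_j^{1/5}\le CT$.

From (9) and (15),
$$\|\Sigma_j\|_2+\|\nabla U_j\|_2+\|U_j\|_{W^{1,4}}\le Cb_j\ell_j^{1/2},\qquad\|\nabla U_j\|_8\le Cb_j\ell_j^{1/4},\qquad\|U_j\|_{W^{2,4}}\le Cb_j\ell_j^{-1/2}.$$
Since $\dot P_j=\gamma_jJP_j$,
$$(\partial_t\Sigma_j)\circ P_j=M_je^{-2g_j}\big(\partial_t+2\gamma_j-\gamma_jJy\cdot\nabla_y\big)(n_j\otimes n_j).$$
So $\|\partial_t\Sigma_j\|_{L^{9/8}_TL^4}\le C\lambda_j^2\ell_j^{1/2}$. As $\Sigma_j$ is supported in the unit disc, (9) gives the same bound for $\partial_tU_j$ in $L^{9/8}_TW^{1,4}$. Summing proves (19).

Heat smoothing gives
$$\|e^{t\Delta}U_j(0,\cdot)\|_{W^{3,4}}\le C\lambda_j\min\big(t^{-1}\ell_j^{1/2},\,t^{-1/2}\ell_j^{-1/2}\big)\le C\lambda_j\ell_j^{1/4}t^{-7/8}.$$
Since $t^{-7/8}\in L^{9/8}(0,1)$, the first bound in (20) follows.

Use the $W^{2,4}$ bound for $U_j$ on $|x|\le6r_j$, and (10) elsewhere. This gives
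$$\big\||x|^{3/4}\nabla^2U_j\big\|_4\le Cb_jr_j^{3/4}\ell_j^{-1/2},\qquad\text{hence}\qquad\big\||x|^{3/4}\nabla^2U\big\|_4\le C.$$
We also have $\|v\|_\infty\le C\|v\|_{W^{1,4}}\le C$. Since $v(t,0)=0$, Morrey's inequality gives $|v(t,x)|\le C\|\nabla v\|_8|x|^{3/4}$. A point is removable for $W^{1,4}(\mathbb R^2)$, so
$$\|v\cdot\nabla v\|_{W^{1,4}}\le C\big(1+\|\nabla v\|_8^2+\|\nabla^2w\|_4\big)\le C\big(1+\|w\|_{W^{3,4}}^{1/2}\big).$$
The last step uses the Gagliardo–Nirenberg inequalities $\|\nabla w\|_8^2\le C\|w\|_\infty\|\nabla^2w\|_4$ and $\|\nabla^2w\|_4^2\le C\|\nabla w\|_4\|\nabla^3w\|_4$. Hölder's inequality in time finishes the proof. ∎

We will use the standard estimate for the linear system
$$\partial_tf+R\cdot\nabla f+\Gamma(t)f=Ef+F\qquad\text{on }\mathbb R^2,$$
where $\Gamma(t)\ge0$ is a bounded diagonal matrix independent of the space variable. If $f(0)\in W^{2,4}$ and $R,E,F\in L^1_TW^{2,4}$, there is a unique solution in $L^\infty_TW^{2,4}$, and
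$$\|f\|_{L^\infty_TW^{2,4}}\le C\big(\|f(0)\|_{W^{2,4}}+\|F\|_{L^1_TW^{2,4}}\big)\exp\big(C\|(R,E)\|_{L^1_TW^{2,4}}\big).\tag{21}$$
This is the componentwise $L^4$ energy estimate for $f$, $\nabla f$ and $\nabla^2f$. The commutators are controlled by $W^{2,4}\subset W^{1,\infty}$, and the term with $\Gamma$ has the good sign.

**Lemma 8 (background stress).** *There is a symmetric $\sigma_0\in W^{2,4}$, supported in the closed unit disc, with $I+2\sigma_0$ smooth and positive definite away from $0$, such that the following holds. For every element of $\mathcal K$, equation (2) with velocity $v$ has a symmetric equivariant solution $\sigma\in C([0,T];L^2)$ with $\sigma(0)=\sigma_0$ and*
$$\|\sigma\|_{L^\infty_T(W^{2,4}\cap L^2)}\le C .$$

*Proof.* By (16) and (10), $|U_j(t,x)|\le Cb_j|x|\min(1,r_j^2/|x|^2)$. Also $r_j\le6^{-j}\ell_0$. So for $0<\rho\le\frac14$,
$$\int_0^T\sup_{|x|\ge\rho}\frac{|v(t,x)|}{|x|}\,dt\le C\varepsilon\log\frac1\rho<\frac12\log\frac1\rho .$$
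Hence trajectories starting in $\{|x|\ge\sqrt\rho\}$ stay in $\{|x|>\rho\}$ up to time $T$.

Let $\zeta\ge0$ be smooth and radial, equal to $0$ for $|x|\le\frac12$ and to $1$ for $|x|\ge1$. For $k\ge0$ put $\rho_k=4^{-k-1}$ and $v^{(k)}=\zeta(x/\rho_k)v$. For each $k$, the quantity
$$\|v^{(k)}\|_{L^1_TW^{3,4}}+\|\nabla v^{(k)}\|_{L^1_TL^2}$$
is bounded uniformly on $\mathcal K$. For the second norm, use (19) and (K2). For the first, use (K2) for $w$, (10) for the $U_j$ with $6^{1-j}\ell_0\le\rho_k/2$, and (9) and (16) for the finitely many others. When $k=0$ there are no others, so the bound is absolute.

Let $\sigma^{(k)}$ solve (2) with velocity $v^{(k)}$ and data $I+2\sigma^{(k)}(0)=\zeta(2^kx)I$. By (21) and the $L^2$ energy estimate,
$$\|\sigma^{(k)}\|_{L^\infty_T(W^{2,4}\cap L^2)}\le K_k$$
uniformly on $\mathcal K$, with $K_0$ absolute.

The tensor $I+2\sigma^{(k)}$ solves the homogeneous equation (3) with velocity $v^{(k)}$, and is initially supported in $\{|x|\ge\sqrt{\rho_k}\}$. It therefore stays supported in $\{|x|>\rho_k\}$, where $v^{(k)}=v$. So $\sigma^{(k)}$ solves (2) with velocity $v$.

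Choose $\omega_k>0$ with $\sum_{k\ge0}\omega_k=1$ and $\sum_{k\ge1}\omega_kK_k\le1$. Since (2) is affine in the stress, $\sigma=\sum_k\omega_k\sigma^{(k)}$ has all the stated properties. ∎

## 5. The fixed point

We define a map $((n_j),w)\mapsto((n_j^+),w^+)$ on $\mathcal K$.

**New profiles.** Extend $E_j,R_j$ from $Q$ to $\mathbb R^2$ by a fixed bounded extension operator for $W^{2,4}$. Solve
$$\partial_tn_j^++R_j\cdot\nabla n_j^++\gamma_j(I-J)n_j^+=E_jn_j^+,\qquad n_j^+(0)=\chi e_1.\tag{22}$$
The matrix $\gamma_j(I-J)=\operatorname{diag}(0,2\gamma_j)$ is nonnegative and annihilates $e_1$. Apply (21) to $f=n_j^+-\chi e_1$, with $F=\chi E_je_1-(R_j\cdot\nabla\chi)e_1$. By Lemma 6,
$$\|n_j^+-\chi e_1\|_{L^\infty_TW^{2,4}}\le C\varepsilon\le\sqrt\varepsilon .$$

The support of $n_j^+$ moves by at most $C\varepsilon$, so it stays in a fixed compact subset of $Q$. Thus the extension plays no role. Since $E_j$ and $R_j$ are equivariant on $Q$, uniqueness gives $n_j^+(t,\pm Jy)=Jn_j^+(t,y)$.

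Finally, (22) gives $\|\partial_tn_j^+\|_4\le C\beta_j+C\varepsilon\gamma_j$. The $L^{9/8}(0,T)$ norm of this is at most $C(1+\varepsilon\lambda_j)\le\lambda_j$. So (K1) holds.

**New velocity.** With $\sigma$ as constructed in Lemma 8, solve
$$\partial_tv^+-\Delta v^+=\mathbb P\operatorname{div}(\Sigma+\sigma-v\otimes v),\qquad v^+(0)=0,\tag{23}$$
and put $w^+=v^+-U$. This field is equivariant and divergence free.

The tensor in (23) is bounded by $C$ in $L^\infty_TL^2$. So $v^+\in C([0,T];L^2)$ and
$$\|v^+\|_{L^\infty_TL^2}+\|\nabla v^+\|_{L^2_TL^2}\le CT^{1/2}.$$
By (19), also $\|\nabla w^+\|_{L^2_TL^2}\le CT^{1/2}$.

Since $-\Delta U=\mathbb P\operatorname{div}\Sigma$,
$$\partial_tw^+-\Delta w^+=\mathbb P(\operatorname{div}\sigma-v\cdot\nabla v)-\partial_tU,\qquad w^+(0)=-U(0,\cdot).$$
By Lemmas 7 and 8, the right side has norm at most $CT^{4/9}$ in $L^{9/8}_TW^{1,4}$. We use maximal regularity for the heat equation: if $u(0)=0$ and $T\le1$, then
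$$\|u\|_{L^{9/8}_TW^{3,4}}+\|\partial_tu\|_{L^{9/8}_TW^{1,4}}+\|u\|_{L^\infty_TW^{1,4}}\le C\|(\partial_t-\Delta)u\|_{L^{9/8}_TW^{1,4}} .$$
Apply this to $u=w^++e^{t\Delta}U(0,\cdot)$ and use (19) and (20). We obtain $\|w^+\|_X\le CT^{4/9}\le1$. So (K2) holds, and the map sends $\mathcal K$ into itself.

**Compactness and continuity.** Give each $n_j$ the weak topology of $L^{9/8}_TW^{2,4}\cap W^{1,9/8}(0,T;L^4)$. Give $w$ the weak topology of $L^{9/8}_TW^{3,4}\cap W^{1,9/8}(0,T;W^{1,4})$. These spaces are separable and reflexive, and (K1), (K2) define bounded closed convex sets. So $\mathcal K$ is convex, compact and metrizable in the product topology. It contains the element $n_j=\chi e_1$, $w=0$.

Take a convergent sequence in $\mathcal K$. By the Aubin–Lions–Simon lemma [13], each $n_j$ converges uniformly, and $w$ converges locally uniformly and in $L^1_TW^{1,4}_{\rm loc}$. By induction on $j$, the functions $g_j$, $a_j$, $\gamma_j$ and $\Sigma_j$ converge uniformly. By (15) and (9), $\Sigma$ converges in $L^\infty_T(L^{4/3}\cap L^4)$ and $U$ converges in $L^\infty_TW^{1,4}$. Hence $v$ converges locally uniformly and in $L^1_TW^{1,4}_{\rm loc}$, and $E_j,R_j$ converge in $L^1_TL^4(Q)$.

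Each $n_j^+$ and each $\sigma^{(k)}$ is bounded in $L^\infty_TW^{2,4}$ along the sequence. The coefficients of their linear equations converge strongly, so every weak-$*$ limit point solves the limiting initial value problem. That problem has a unique solution. Thus $n_j^+$, $\sigma^{(k)}$ and $\sigma$ converge weakly to the fields associated with the limit. By (23), so does $w^+$. The map is therefore continuous.

By the Schauder–Tychonoff theorem, it has a fixed point.

## 6. Proofs of Theorem 2 and Corollary 3

Take a fixed point and put $\tau=\sigma+\Sigma$.

**The equations.** Since $v^+=v$, equation (23) is (1), with $v(0)=0$. Let $y=P_j^{-1}x$ and $B_j(t,x)=M_j^{1/2}e^{-g_j}n_j(t,y)$. Then $D_ty=R_j(y)$, and (22) gives
$$D_tB_j=\big(\gamma_jI-\gamma_j(I-J)+E_j(y)\big)B_j=\nabla v\,B_j .$$
So $\Sigma_j=B_j\otimes B_j$ solves the homogeneous equation (3). The series $\sum_j\Sigma_j$ converges in $C([0,T];L^2)$, and $v\in L^\infty_TW^{1,4}$ is divergence free. Hence $\Sigma$ also solves (3), and $\tau$ solves (2).

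**Regularity before $T$.** Let $p=2/(1-\alpha)$. By (15) and (13),
$$\|\Sigma(t)\|_{W^{1,p}}\le C\sum_jb_j\ell_j^{-\alpha}\le\frac{C\varepsilon}{(T-t)^2}\sum_j\lambda_j^{-1}\ell_j^{-\alpha}.$$
The series converges, because $8^\alpha<1+3\alpha$ for small $\alpha$. So $\tau\in L^\infty_{T'}C^\alpha$ for every $T'<T$. Since $v\in L^\infty_TW^{1,4}\subset L^\infty_TC^{1/2}$, estimate (6) gives $v\in L^\infty_{T'}C^{1+\alpha}$. Thus $(v,\tau)$ is a $C^\alpha$ solution.

**Property 1.** The initial stress is
$$\tau(0,x)=\sigma_0(x)+\sum_jM_je^{-2g_j(0)}\chi^2\big(P_j(0)^{-1}x\big)\,e_1\otimes e_1 .$$
The summands are smooth and nonnegative, and their supports accumulate only at $0$. With Lemma 8, this gives the stated properties of the data.

Let $(v',\tau')$ be any $C^\alpha$ solution, and put $(\delta v,\delta\tau)=(v'-v,\tau'-\tau)$. On $[0,T']$, the gradient $\nabla\tau$ is bounded in $L^p+L^4$ with $p>2$. Hence $\|\delta v\cdot\nabla\tau\|_2\le K\|\delta v\|_{H^1}$. Writing $\nabla v'\tau'-\nabla v\,\tau=\nabla\delta v\,\tau'+\nabla v\,\delta\tau$, the $L^2$ energy estimate gives
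$$\tfrac d{dt}\big(\|\delta v\|_2^2+\|\delta\tau\|_2^2\big)+\|\nabla\delta v\|_2^2\le K\big(1+\|\tau'\|_\infty^2\big)\big(\|\delta v\|_2^2+\|\delta\tau\|_2^2\big).\tag{24}$$
Here $K$ depends only on $(v,\tau)$ and $T'$. Uniqueness follows.

**Property 2.** The layers have disjoint supports. So (15) and (13) give $\|\Sigma(t)\|_\infty\le C\varepsilon/s$.

For the lower bound, note that $\lambda_0s\le1$, so some $j$ satisfies $1\le\lambda_js\le2$. For this $j$, (14) gives $g_j\le2m_js\le4$. By (K1), $\|\Sigma_j(t)\|_\infty\ge cM_j\ge c\varepsilon/s$.

The background is negligible, since $\|\sigma\|_\infty\le C$ while $\varepsilon/s\ge\varepsilon^{-8}$. As $\varepsilon=3\alpha$, property 2 follows.

**Property 3.** Bernstein's inequalities and (15), with $p=2$ and $p=\infty$, give
$$\|\Delta_q\Sigma_j\|_\infty\le Cb_j\min\big(2^q\ell_j,\,(2^q\ell_j)^{-1}\big).$$
Integrating in time and summing over $j$ gives $\int_0^T\|\Delta_q\Sigma\|_\infty dt\le C\varepsilon$. The background contributes at most $CT\le C\varepsilon$.

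**Property 4.** By (15), $\|\Sigma(t)\|_{1/\alpha}\le C\sum_j\lambda_j\ell_j^{2\alpha}$. This is finite because $1+3\alpha<8^{2\alpha}$. The remaining bounds follow from (19), (K2), Lemma 8 and the energy estimate for (23). Theorem 2 is proved. ∎

**Proof of Corollary 3.** Mollify $\tau(0)$ with nonnegative compactly supported kernels. The resulting $\tau_0^k\in C_c^\infty$ are bounded in $C^\alpha\cap L^1$, converge to $\tau(0)$ in $L^2$, and satisfy $I+2\tau_0^k>0$ everywhere.

Suppose that, for some $M$, each $(0,\tau_0^k)$ had a $C^\alpha$ solution on $[0,T)$ with $|\tau^k|\le M$. By (24), $\tau^k(t)\to\tau(t)$ in $L^2$ for every $t<T$. Then $|\tau|\le M$, which contradicts property 2. ∎
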